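\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmnn}{Theorem}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Cl}{\mathrm{Cl}^{(m)}}

\begin{document}

\title{An Integral Gross--Kohnen--Zagier Theorem for Higher-Codimensional Heegner Cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

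The classes of Heegner divisors on a modular curve are the Fourier coefficients of a modular form of weight $\frac32$. This is the theorem of Gross, Kohnen, and Zagier \cite{GKZ}, which Borcherds \cite{B} extended to Shimura curves. Kudla, Rapoport, and Yang \cite{KRY} showed that it persists on integral models of Shimura curves, where the divisors acquire vertical components. We prove a statement of this kind for Heegner cycles of every higher codimension, modulo rational equivalence, and we also bound the torsion in the resulting relations.

Let $\cA\to X$ be a universal Abelian surface over a Shimura or modular curve, and let $W=\cA^m$ be its $m$th fiber power, with $m\geq1$. The transcendental lattice $L$ of a very general fiber has signature $(2,1)$. A vector $\lambda\in L^*$ of negative norm becomes a divisor class over the CM point $\lambda^\perp$, so that $\lambda^m$ defines a cycle of codimension $m+1$ on $W$. Zemel \cite[Theorem 4.6]{Ze} proved that the sums of these cycles over $\lambda\in L+\gamma$ with $\lambda^2=-2n$ form a cusp form of weight $\frac32+m$. His coefficients lie in a group whose relations are defined by singularities of automorphic forms, and not by an equivalence relation on algebraic cycles. In the Chow group one must first project $\lambda^m$ to its harmonic part, as in the usual definition of Heegner cycles (see Section \ref{Compl}).

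We take $X$ to be any regular model over $\ZZ$ to which the Abelian surface extends. The moduli problem used in \cite{KRY} then defines Heegner cycles $y_{n,\gamma}$ on the arithmetic scheme $W$ (Definition \ref{Heeg}). They may have components in bad fibers. Our result is the following

\begin{thmnn}
For every indefinite quaternion algebra over $\QQ$, every order and level, every such model $X$, and every $m\geq1$:
\begin{enumerate}[$(i)$]
\item The series $\sum y_{n,\gamma}q^ne_\gamma$ is a cusp form of weight $\frac32+m$ and representation $\rho_L^*$ with coefficients in $CH^{m+1}(W)\otimes\QQ$. No prime is removed from $\mathrm{Spec}\,\ZZ$.
\item There is one integer $c>0$ such that the cycles $cy_{n,\gamma}$ generate a free Abelian group of finite rank in the integral Chow group $CH^{m+1}(W_\QQ)$ of the generic fiber. They satisfy there all the integral linear relations satisfied by the coefficients of these cusp forms.
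\end{enumerate}
\end{thmnn}

When $X$ is projective, part $(i)$ lifts to the arithmetic Chow group of Gillet and Soul\'e. In the split case the results extend to the compactified Kuga--Sato schemes.

The closest earlier result is due to Du \cite{Du}, who settled a conjecture from \cite{DP}. He proves the modularity of twisted Heegner cycles over $X_0(N)$ in Chow groups with complex coefficients, and also for their admissible arithmetic extensions. His proof uses graphs of isogenies of elliptic curves, so it concerns the split algebra. Like ours, it passes through Kummer surfaces and discards classes supported in codimension two on the base. Before that, Sreekantan \cite{Sr} had found some rational equivalences for $m=1$, and modularity results for height pairings were obtained in \cite{Zh}, \cite{BEY}, and \cite{Q}. The theorem above goes further in three respects. It covers all the Shimura curves of \cite{Ze}, it includes the vertical components on arbitrary regular models, and it holds with integral coefficients on the generic fiber. Part $(ii)$ is not a formal consequence of rational modularity, since the torsion in these Chow groups is not known to have bounded exponent. It is the finite generation which Bass's conjecture predicts for this subgroup.

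\medskip

The relations come from K3 surfaces with a pencil of plane cubics. Sections of the pencil through given points are zeros of a section of a vector bundle on a projective bundle. The associated Euler class is supported on Noether--Lefschetz divisors, and computing it in two ways gives a monic recursion for the Noether--Lefschetz cycles, valid over $\ZZ$. We never evaluate its coefficients. We show that it leaves exactly as many free parameters as there are cusp forms, which forces modularity. Restriction to Kummer surfaces then gives the theorem away from finitely many vertical curves. These curves are treated by a computation on the Moret-Bailly family and a Hodge index argument.

Several tools are borrowed. The spaces of sections are the quasimap spaces of Givental \cite{Giv}, and our removal of base points is modeled on the wall-crossing of \cite{CK} and \cite{Zho}. The expansion into clusters of points follows \cite{Li}. The test cycles near the boundary are a topological version of the local obstructions of \cite{BF}, and division by theta series is used in \cite{YZZ}. The Fourier invariance on supersingular curves is an instance of the local modularity of \cite{LZ}. Virtual classes, on Quot schemes, also serve as a source of rational equivalences in \cite{OAI}.

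There are four sections. Section \ref{Cyc} defines the cycles and describes the exceptional vertical curves. Section \ref{Sec} establishes the recursion on K3 surfaces. Section \ref{Mod} deduces modularity from it and transfers the result to Abelian surfaces. Section \ref{Rel} deals with the vertical curves, proves the main theorem, and gives its consequences.

\section{Heegner Cycles on Integral Models\label{Cyc}}

In this Section we define the cycles and collect the facts about supports and about fibers in positive characteristic which are needed later.

\subsection{The Cycles}

Throughout, $X$ is a regular integral scheme of dimension 2, flat and quasi-projective over $\ZZ$, and $\cA\to X$ is an Abelian scheme of relative dimension 2 which is not isotrivial over $X_\QQ$. We assume that the N\'eron--Severi group $N$ of its geometric generic fiber has rank 3 and is defined over $X$. The endomorphism algebra of this fiber is then an indefinite quaternion algebra. For a complex fiber $A$ let $L=N^\perp\subseteq H^2(A,\ZZ)$. The unimodularity of $H^2(A,\ZZ)$ identifies $L^*/L$ with $N^*/N$, and the dual Weil representation $\rho_L^*$ with $\rho_N$. Every universal family in \cite{Ze} has such models, and $L$ is the lattice denoted $\tilde\Lambda$ there.

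Let $\mathcal{NS}$ be the scheme of symmetric homomorphisms $\beta:\cA\to\cA^\vee$. It is unramified over $X$. We write $[\beta]$ for the pull-back of the Poincar\'e class along $(1,\beta)$. This divisor class is symmetric, is additive in $\beta$, and lifts $2\beta$. For each $\gamma\in N^*/N$ fix a representative $\nu\in N^*$. For $n>0$ let $Z_{n,\gamma}\subseteq\mathcal{NS}$ parametrize those $\beta$ whose projection to $N_\QQ$ is $\nu$ and for which $\lambda=\beta-\nu$ satisfies $\lambda^2=-2n$. It is finite over $X$. The obstruction to deforming a line bundle lies in the line $H^2(\cO)$. Hence $Z_{n,\gamma}$ is, \'etale locally, a Cartier divisor on $X$, with normal bundle $\det\mathrm{Lie}\,\cA^\vee$.

Let $\pi_2\in CH^2(\cA^2)_\QQ$ be the Deninger--Murre projector onto relative $H^2$ (\cite{DM}, and \cite{AHP} for general bases). Subtracting the orthogonal projector onto the classes $[\beta]$ with $\beta\in N$ gives a self-transpose projector $\pi_L$ of trace 3. The classical formula for the harmonic part of a tensor in three variables involves only permutations, contractions, and insertions of the quadratic form. Applied to $\pi_L^{\otimes m}$ it defines a self-transpose relative projector $P_m$ on $W=\cA^m$. This projector is invariant under permutations, and it annihilates every class $\pi_L\times\zeta$ with $\zeta$ on $\cA^{m-2}$. We fix an integral cycle $\widetilde P_m$ representing a positive multiple of $P_m$.

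\begin{defn}\label{Heeg}
The \emph{Heegner cycle} $y_{n,\gamma}$ is obtained by pushing $[\beta]^{\times m}$ forward from $W\times_XZ_{n,\gamma}$ to $W$ and applying $\widetilde P_m$. We consider it in $CH^{m+1}(W)_\QQ$ and in the integral Chow group $CH^{m+1}(W_\QQ)$.
\end{defn}

Over $\CC$ this is a fixed multiple of the harmonic projection of the $m$-divisor $y^{(m)}_{n,\gamma}$ of \cite{Ze}.

Consider a formal $q$-series with coefficients in an Abelian group $G$. We say that it lies in a given space of modular forms if its image under every homomorphism $G\to\CC$ does. We call a series, or a sequence, \emph{bounded} if some non-zero integral multiple of it has all its coefficients in a finitely generated subgroup of $G$. Boundedness is preserved under multiplication by Laurent series with integral coefficients.

\subsection{Cycles with Small Support on the Base}

We use the intersection theory of \cite{Fu}, including Chapter 20, and its extension to algebraic spaces and unramified local embeddings \cite{EG}, \cite{Kr}. On regular schemes which are not smooth over $\ZZ$, products are taken with rational coefficients \cite{GS}. For a flat proper map $V\to Y$, let $\Fil^aCH(V)$ be generated by the subvarieties whose image in $Y$ has codimension at least $a$. Relative correspondences preserve this filtration.

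\begin{lem}\label{fil}
Assume that $Y$ is regular and flat over $\ZZ$, and in $(ii)$ and $(iii)$ that $V\to Y$ is smooth.
\begin{enumerate}[$(i)$]
\item The $b$th Chern class of a vector bundle on $Y$ maps $\Fil^a$ to $\Fil^{a+b}$.
\item Pull-back along $Y'\to Y$ preserves $\Fil^a$ if this map is a regular embedding, or if $Y$ is smooth and $Y'$ is flat over $\ZZ$.
\item The product of two classes in $\Fil^1$ lies in $\Fil^2$.
\end{enumerate}
\end{lem}

\begin{proof}
For a line bundle, $(i)$ follows by choosing a rational section over the image of the given subvariety. The definition of Segre classes gives the general case.

The second case of $(ii)$ reduces, through the graph, to a flat pull-back followed by a local regular embedding. For the latter, a cycle over $Z\subseteq Y$ specializes to a cycle over the normal cone of $Z\times_YY'$ in $Z$. This cone has codimension at least $a$ in the normal bundle, whose rank we call $b$. To intersect with the zero section, one takes the closure in the projective completion, applies $c_b$ of the universal quotient bundle, and pushes forward \cite[Proposition 3.3]{Fu}. By $(i)$ the Chern class raises the filtration by $b$, and the push-forward lowers it by at most $b$.

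For $(iii)$ we may remove a subset of codimension 2 from $Y$, and thus assume that both classes come from the same regular divisor. The self-intersection formula and $(i)$ then apply.
\end{proof}

We recall an argument of Soul\'e (\cite{So}, see also \cite{Ka}). Let $\mathfrak m$ be a Chow motive over a finite field which is cut out of a product of curves and Abelian varieties, up to twist. Then
\begin{equation}\label{Soule}
\mathrm{Hom}(1,\mathfrak m)=0\quad\text{if 1 is not a Frobenius eigenvalue of }\mathfrak m.
\end{equation}
Indeed, $\mathrm{Frob}-1$ vanishes on this group, and it is invertible on $\mathfrak m$ by Kimura's nilpotence theorem \cite{Ki}. In particular $P_m$ kills $CH^{m-1}(W_x)_\QQ$ for every closed point $x\in X$, so it kills $\Fil^2CH^{m+1}(W)_\QQ$. Hence the group
\[\Cl(X)=P_mCH^{m+1}(W)_\QQ\]
does not change when finitely many closed points are removed from $X$. Pull-back to a regular finite flat cover is injective on it, and takes $y_{n,\gamma}$ to $y_{n,\gamma}$.

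\subsection{Exceptional Curves}

We call a vertical prime divisor of $X$ \emph{exceptional} if the geometric Picard number of $\cA$ at its generic point exceeds 3.

The basic example is the family of Moret-Bailly \cite{MB}. Let $E$ be a supersingular elliptic curve over $\overline\FF_p$. The subgroups $\alpha_p\subseteq E^2$ are parametrized by $\PP^1=\PP(\mathrm{Lie}\,E^2)$, and the quotients form a polarized Abelian scheme $\cA'\to\PP^1$. Its Lie algebra, like that of its dual, has degree $1-p$. Let $N_0=NS(E^2)$ be the group of Hermitian $2\times2$ matrices $h$ over $\mathrm{End}(E)$, with the rescaled form $h^2=\frac2p\det h$. The action on $\mathrm{Lie}\,E^2$ is a surjection $h\mapsto\overline h$ onto the Hermitian matrices over $\FF_{p^2}$. Denote its kernel by $N_1$. Since the different of $\mathrm{End}(E)$ is the prime above $p$, we have $N_1^*=N_0$.

\begin{lem}\label{MBNS}
Pull-back to $E^2$ identifies the scheme $\mathcal{NS}$ of $\cA'$ with $\coprod_{h\in N_0}\PP(\ker\overline h)$, compatibly with the quadratic forms.
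\end{lem}

\begin{proof}
By rigidity the pull-back of $\beta$ is a locally constant element $h\in N_0$. The isogeny has degree $p$, which accounts for the rescaling. Over any base, $h$ descends if and only if it kills the subgroup $\alpha_p$ and its commutator pairing is trivial on that subgroup. As $\alpha_p$ has height one, the first condition says that $\overline h$ kills its Lie algebra. The second is automatic. Indeed, a central extension of $\alpha_p$ by $\mathbb G_m$ is generated by $\mathbb G_m$ and the kernel of Frobenius, and its Lie algebra has rank 2 with a central line, so it is commutative.
\end{proof}

\begin{lem}\label{exc}
There are finitely many exceptional curves. Over a finite cover of such a curve, $\cA$ is either constant and isogenous to the square of an elliptic curve, or the pull-back of $\cA'$ along a non-constant map.
\end{lem}

\begin{proof}
The geometric generic fiber over the curve has an endomorphism algebra which strictly contains a quaternion algebra. It is therefore isogenous to $E^2$ with $E$ defined over $\overline\FF_p$. If $E$ is ordinary, then the finite subgroups of $E^2$ are rigid and the surface is constant. Otherwise it is a quotient $E^2/\alpha_p$ by \cite{Oo}. These isomorphisms extend over a normal finite cover of the curve.

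The curves of the first kind are contracted by the map to a moduli space of polarized Abelian surfaces, and this map is quasi-finite on $X_\QQ$. For a curve of the second kind we have $N\subseteq N_1$. The form on $N_1/pN_1$ has rank 2, so $p$ divides $\det N$. Hence both kinds are finite in number.
\end{proof}

We write $X^\circ$ for the complement of the exceptional curves.

\section{Sections of Cubic Pencils on K3 Surfaces\label{Sec}}

In this Section we prove the recursion from which all our relations are derived. Only its statement, in Propositions \ref{Euler} and \ref{local}, and the notation of the next two subsections are used later. For standard facts on K3 surfaces we refer to \cite{Hu}.

\subsection{The Moduli Space}

Let $M=\ZZ F\oplus\ZZ H$, with $F^2=0$, $FH=3$, and $H^2=20$. Let $\mathfrak B$ be the stack over $\ZZ$ of K3 surfaces with line bundles $F$ and $H$ having these intersection numbers and satisfying three conditions: $M$ is primitive, $H$ is nef, and the classes of $F$ and $H$ in $H^1(\Omega^1)$ are independent. The last condition makes $\mathfrak B$ smooth over $\ZZ$. It is of finite type, but not separated.

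The automorphism groups act faithfully on the sections of suitable nef and big bundles $aH+bF$, so $\mathfrak B$ is a quotient stack. As in \cite{EG}, we replace it by an algebraic space $B$ which is open in a vector bundle over $\mathfrak B$, with complement of large codimension. Let $\cS\to B$ be the universal surface. By part $(ii)$ of Lemma \ref{fil}, the groups $CH(\cS^r)/\Fil^2$ can be pulled back along any map $Y\to\mathfrak B$ with $Y$ regular and flat over $\ZZ$: pull back to the vector bundle over $Y$, and restrict to its zero section.

If $xF=i$ and $xH=e$, then the projection of $x$ to $M_\QQ$ has square
\begin{equation}\label{proj}
(6ie-20i^2)/9.
\end{equation}
By the Hodge index theorem, a divisor class $x$ of square $-2$ cannot have $i\neq0$ and $ie\leq0$. Thus $F$ is nef, and every root orthogonal to $H$ is orthogonal to $M$.

Let $\Lambda$ be the complement of $M$ in the K3 lattice. It has signature $(2,18)$ and contains two orthogonal hyperbolic planes, and $\Lambda^*$ is the quotient of the K3 lattice by $M$. We have $\Lambda^*/\Lambda=\ZZ/9\ZZ$, with $-\lambda^2/2\equiv-\mu^2/9\pmod\ZZ$ on the class $\mu$. Let $\Lambda_1\subseteq\Lambda^*$ be the union of the classes 1, 4, and 7, which is the image of $\{\beta\,|\,\beta F=1\}$. Each $\lambda\in\Lambda_1$ comes from exactly one $\beta$ with $\beta F=1$ and $\beta^2=-2$. If $\beta H=e$, then \eqref{proj} gives
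\[-\lambda^2/2=(3e-1)/9.\]
By the Torelli theorem, the period map on marked objects of $\mathfrak B(\CC)$ is a surjective local isomorphism onto the period domain of $\Lambda$, and it is bijective away from the hyperplanes of roots. The markings are permuted by the discriminant kernel of $\Lambda$.

\begin{lem}\label{NL}
\begin{enumerate}[$(i)$]
\item At the generic points of $B$ and of the fibers $B_{\FF_p}$, the geometric N\'eron--Severi group is $M$.
\item For each $e\geq1$, the vectors $\lambda\in\Lambda_1$ which are primitive in $\Lambda^*$ and satisfy $-\lambda^2/2=(3e-1)/9$ define a single prime divisor $D_e\subseteq B$. At its generic point all the members of $|F|$ are integral. The sections of this pencil correspond to the vectors $d\lambda$ with $d\equiv1\pmod3$, and they are defined over the residue field.
\end{enumerate}
\end{lem}

\begin{proof}
Part $(i)$ is clear in characteristic 0. In characteristic $p$ we follow Ogus \cite{Og}. A divisor class $\beta$ is defined over a separable extension of the residue field, and its de Rham class is horizontal. The image of the Kodaira--Spencer map is the annihilator of $M$, of dimension 18. Hence $c_1(\beta)=aF+bH+\omega$ with $\omega\in H^0(\Omega^2)$. Differentiating shows that this image carries $\omega$ into the span of $F$ and $H$, so $\omega=0$. Chern classes are fixed by the Cartier operator, whence $a$ and $b$ lie in $\FF_p$. As $NS/pNS$ injects into de Rham cohomology \cite{Og}, the rank is 2, and $M$ is primitive.

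For $(ii)$, the norm of $\lambda\in\Lambda_1$ determines its class modulo $\Lambda$. Eichler's criterion therefore gives a single orbit. At the generic point of $D_e$ the N\'eron--Severi group is $M+\ZZ\beta\cong U\oplus\langle-2(3e-1)\rangle$, with $F$ in the hyperbolic plane $U$. Since $3e-1>1$, no root is orthogonal to $F$. So the members of $|F|$ are integral, and the classes of square $-2$ and fiber degree 1 are sections. These have distinct degrees with respect to $H$, so each one is Galois invariant.
\end{proof}

The pencil $|F|$ defines $t:\cS\to\PP$, where $\varpi:\PP\to B$ is a $\PP^1$-bundle. In characteristic 0 the bundle $H$ is globally generated. Indeed, Saint-Donat's criterion would otherwise give an isotropic class $x$ with $xH=1$, and \eqref{proj} would force $x=F/3$. At the generic points of $B_{\FF_p}$ the fibers of $t$ are integral, so $H$ is very ample on them. In both cases $R^1t_*H=0$.

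After removing a subset of codimension 2 from $B$, we therefore have a vector bundle $\cV=(t_*H)^\vee$ of rank 3 on $\PP$, and each point $x\in\cS$ defines a line $\ell_x\subseteq\cV_{t(x)}$. The image of $\cS$ in $\PP(\cV)$ is the zero locus of a cubic form $\Phi:\mathrm{Sym}^3\cV\to\cM$, with $\cM$ a line bundle. Riemann--Roch and adjunction give
\[\deg\cV=-9,\qquad\deg\cM=-7.\]

\subsection{Negligible Classes}

On the fiber power $\cS^r$ we write $x_j$, $t_j$, $\ell_j$, $F_j$, and $H_j$ for the objects attached to the $j$th factor.

\begin{defn}\label{negl}
A class in $CH(\cS^r)$ is \emph{negligible} if it is a sum of classes of the following kinds:
\begin{enumerate}[$(a)$]
\item $\zeta-\sigma\zeta$, with $\sigma$ a permutation of the factors;
\item $a\times\zeta$, with $a\in\{1,F,H,FH\}$ and $\zeta\in CH(\cS^{r-1})$;
\item $\Delta\times\zeta$, with $\Delta$ the diagonal and $\zeta\in CH(\cS^{r-2})$;
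\item elements of $\Fil^2$.
\end{enumerate}
The quotient by these classes is denoted $\cR_r$. For a single surface over a field we use the same term, with $(a)$--$(c)$.
\end{defn}

Exterior product makes $\bigoplus_r\cR_r$ a commutative ring. By Lemma \ref{fil}, the image of $\Fil^1$ is an ideal of square zero. Taking closures, a negligible class over the generic point of a divisor of $B$ gives $0$ in $\cR_r$.

\begin{lem}\label{cubic}
Let $E$ be a geometrically integral plane cubic over a field, with hyperplane class $H$, and let $Y$ be a scheme of finite type over that field. Assume that $r\geq2$ or that $E$ is singular. There is an integer $c>0$, depending only on $r$, such that $c\,CH(E^r\times Y)$ lies in the group generated by the classes $\zeta-\sigma\zeta$, $1\times\zeta$, and $H\times\zeta$, together with the classes $\Delta\times\zeta$ if $r=2$.
\end{lem}

\begin{proof}
Taking norms, we may pass to a field extension of bounded degree. We may thus assume that $H=3o$ in $CH_0(E)$ for a smooth rational point $o$. If $E$ is singular, we may also assume that its normalization is $\PP^1$, with rational points above the singularity. The assertion then follows from the projective bundle formula.

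Let $E$ be smooth, with origin $o$. The class $\sum_\sigma\sigma\zeta$ is pulled back from $\mathrm{Sym}^rE\times Y$. This is a projective bundle over $E\times Y$, whose hyperplane class pulls back to $\sum_j\{x_j=o\}$. It remains to treat classes pulled back from $E\times Y$ by the sum map. The graph of that map is a divisor on $E^{r+1}$. By the theorem of the cube it is a sum of divisor classes each involving at most two factors. A term which omits some $x_j$ produces classes of the form $1\times\zeta$, up to permutation. The only other term occurs for $r=2$, and it is $\{x_1+x_2=o\}=2(o\times1)+2(1\times o)-\Delta$.
\end{proof}

\begin{cor}\label{diag}
There is an integer $c>0$, depending only on $r$, with the following property. Let $S$ be the fiber of $\cS$ at the generic point of $B$ or of any $D_e$. Let $\xi\in CH(S^r)$ be of the form $H^2\times\zeta$, or be supported where $x_1$ lies on a singular fiber of $t$, or be supported on $\{t_1=t_2\}$. Then $c\xi$ is negligible.
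\end{cor}

\begin{proof}
By Beauville and Voisin \cite{BV}, the identities $3H^2=20FH$ and $3\Delta_*F=F\times FH+FH\times F$ hold on the geometric generic fiber. Some fixed multiples of them hold on the generic fiber, and these specialize to every $D_e$. This settles the first case.

In the other cases we apply Lemma \ref{cubic}, with one or two factors, first over the generic point of $\PP^1$ and then over closed points. The Chow group of $\PP^1$ is generated by 1 and $F$, and $\{t_1=t_2\}$ has class $F_1+F_2$. The resulting classes therefore push forward to negligible classes and to classes $\Delta_*F\times\zeta$, which are covered by the second identity.
\end{proof}

Let $z_e\in\cR_r$ be the closure of $\Sigma^r$, where $\Sigma$ is the section of degree $e$ at the generic point of $D_e$. It has codimension $r+1$. The section corresponding to $d\lambda$ is congruent to $d\Sigma$ modulo $M$, so it gives $d^rz_e$.

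\subsection{An Euler Class}

Fix $r\geq3$. For $I\subseteq\{1,\ldots,r\}$, consider the open part of $\cS^I$ on which the $t_j$ are distinct. Over it, let $\cV_I\subseteq\cV$ be the sheaf of sections whose value at $t_j$ lies in $\ell_j$ for all $j\in I$. Let $Y_I$ be the closure of the graph of $(\cV_J)_{J\subseteq I}$ in the product of $\cS^I$ and the relative Quot schemes of $\cV$. It is projective and birational over $\cS^I$, and it maps to $Y_J$ for $J\subseteq I$. Put $\cM_I=\cM(-\sum_{j\in I}t_j)$. Since $\Phi$ vanishes on the lines $\ell_j$, it maps $\mathrm{Sym}^3\cV_I$ to $\cM_I$ over the open part, and hence over all of $Y_I$. For $I=\{1,\ldots,r\}$ we write $Y$, $\cV'$, and $\cM'$.

Assume that
\[k\geq k_0=\lceil r/3\rceil+2.\]
Then $\cM'(3k)$ has degree at least $-1$, so $G=R\varpi_*\cM'(3k)$ is a vector bundle on $Y$, of rank $g=3k-6-r$. Represent $R\varpi_*\cV'(k)$, of rank $3k-6-2r$, by a complex of vector bundles $E^0\to E^1$. The non-zero sections $f$ of $\cV'(k)$, up to scalars, form the zero locus of a section of $E^1(1)$ on $\PP(E^0)$. On this locus $\Phi(f)$ is a section of $G(3)$. The two localized top Chern classes define a class on $\{\Phi(f)=0\}$. Its push-forward to $\cS^r$ has codimension $r+1$, and we denote it by $\varepsilon_k$. Thus $\varepsilon_k$ is the image of
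\begin{equation}\label{eps}
\sum_i3^{g-i}c_i(G)\,c_{r+1-i}(E^1-E^0)\cap[Y].
\end{equation}

\begin{prop}\label{Euler}
The sequence $(\varepsilon_k)_{k\geq k_0}$ is bounded in $\cR_r$. Moreover, there is $\alpha\in\cR_r\otimes\QQ$ such that $\varepsilon_k=27^k\alpha$ in $\cR_r\otimes\QQ$ for all $k\geq k_0$.
\end{prop}

\begin{proof}
For non-empty $J$ consider the $K$-theory class
\[\kappa_J=\sum_{I\subseteq J}(-1)^{|J\setminus I|}R\varpi_*\cV_I\]
on $Y_J$. For $j\notin I$, the quotient $\cV_I/\cV_{I\cup\{j\}}$ is a vector bundle on the section $t_j$. This has two consequences. First, the total complex of the cube $(\cV_I)_{I\subseteq J}$ is exact away from $\bigcap_{j\in J}t_j$, so $\kappa_J$ vanishes on the open set where the $t_j$ with $j\in J$ are not all equal. Second, M\"obius inversion gives
\[E^0-E^1=R\varpi_*\cV(k)+\sum_{J\neq\emptyset}\kappa_J\otimes\cO(kF_{\min J}).\]
The same statements hold for $G$, with classes $\kappa'_J$ built from the $\cM_I$ and with $3k$ in place of $k$.

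By \eqref{eps}, a fixed multiple of $\varepsilon_k$ is $3^g$ times a fixed integral polynomial in the Newton classes $i!\,\mathrm{ch}_i$, $i\geq1$, of $G$ and $E^0-E^1$. These classes are additive. Expanding, we obtain monomials in the Newton classes of the $\kappa_J$ and $\kappa'_J$, in the $kF_j$, and in classes from $B$. Modulo $\Fil^2$, only $CH^0(B)$ and the finitely generated group $CH^1(B)$ contribute to the latter. This proves boundedness.

We now use rational coefficients. The sets $J$ occurring in a monomial generate a partition of $\{1,\ldots,r\}$ into connected blocks $I$. After removing a subset of codimension 2 from $B$, all the $Y_I$ are flat over $B$, and $Y$ maps birationally onto the fiber product of the $Y_I$ over the blocks. The monomial therefore pushes forward to a class from $B$ times an exterior product of classes on the $\cS^I$. Each of these is supported where all the $t_j$ with $j\in I$ coincide.

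For $|I|=1$ such a class is a polynomial in $F$, $H$, and classes from $B$. So for every block, Corollary \ref{diag} shows that the class is negligible on the generic fiber, and hence lies in the image of $\Fil^1$. It follows that a monomial vanishes in $\cR_r\otimes\QQ$ if it has at least two blocks, or if it contains a class of positive degree from $B$.

Consider finally a monomial $F_j\mu$ with one block. Then $\mu$ comes from the $r$th fiber power of $\cS$ over $\PP$. The fibers of $t$ over points of codimension at most 1 in $\PP$ are geometrically integral. As $r\geq3$, Lemma \ref{cubic} expresses $\mu$ as a combination of classes $\zeta-\sigma\zeta$, $1\times_\PP\zeta$, and $H\times_\PP\zeta$, plus a class supported in codimension 2 on $\PP$. The former classes keep their shape after multiplication by $F$. They push forward to negligible classes, because $\{t_1=t_2\}$ is $F_1+F_2$ plus a class from $B$. The last class, multiplied by $F$, is supported in codimension 3 on $\PP$, so it lies in $\Fil^2$.

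The surviving monomials do not depend on $k$, and $3^g$ is a constant multiple of $27^k$.
\end{proof}

\subsection{The Local Contributions}

The second evaluation of $\varepsilon_k$ uses its support.

\begin{prop}\label{local}
There are integers $a_{k,e}$, and an integer $c>0$ depending only on $r$, such that for all $k\geq k_0$ we have
\[c\,\varepsilon_k=c\Big(z_k+\sum_{e<k}a_{k,e}z_e\Big)\quad\text{in }\cR_r.\]
\end{prop}

\begin{proof}
A non-zero solution of $\Phi(f)=0$ defines a section of the pencil of degree at most $k$. By Lemma \ref{NL}, $\varepsilon_k$ is therefore a sum, modulo $\Fil^2$, of contributions from the generic points of the $D_e$ with $e\leq k$. Fix such a point. Let $S$ be the fiber there and $\xi\in CH^r(S^r)$ the contribution.

We work over the henselian local ring of $B$ at this point. Let $T\subseteq\cS^r$ be the open set where the $t_j$ are distinct and the fibers over them are smooth, and put $T_0=T\cap S^r$. Let $\mathrm{pr}_j:T\to T^{(j)}$ be the map which forgets $x_j$ but remembers $t_j$. It is smooth and proper. We call a class in $K_0(T_0)$ \emph{ambient} if it is a sum of classes $\ell_j^{\otimes a}\otimes\mathrm{pr}_j^*\kappa$.

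\emph{Spaces of sections.} Let $\mathcal C$ be a family of curves over a base mapping to $T$, obtained from $\PP$ by attaching chains of rational curves at the points $t_j$. Let $p_j$ be a smooth point on the last component of the $j$th chain, with $p_j=t_j$ if the chain is empty. Define $\cV'$ and $\cM'$ on $\mathcal C$ as before, using the $p_j$. For a line bundle $\cL$ on $\mathcal C$, let $Q(\mathcal C,\cL)$ be the derived zero locus of
\[\Phi:R\Gamma(\cV'\otimes\cL)\longrightarrow R\Gamma(\cM'\otimes\cL^3),\]
modulo scalars. We use only points $f$ which do not vanish identically on any component. At such a point the cokernel of $d\Phi(f)$ has finite length, since the cubics involved are smooth. Hence $Q(\mathcal C,\cL)$ is quasi-smooth there, and its structure sheaf has a class in the Grothendieck group of coherent sheaves.

For an open substack $R$ of this locus which is Deligne--Mumford and proper over $T$, let $\langle R\rangle$ be the push-forward of this class. It is supported over the closed point, so by d\'evissage $\langle R\rangle\in K_0(T_0)$. We start with $\mathcal C=\PP$, $\cL=\cO(k)$, and $R=\{f\neq0\}$. Gysin maps in $K$-theory respect the filtration by dimension and induce those of Chow groups \cite{Gi}. So for this initial $R$, the class $\langle R\rangle$ has codimension at least $r$ and leading term $\xi|_{T_0}$. Its $r$th Newton class is thus $r!\,\xi|_{T_0}$ \cite[Example 15.3.1]{Fu}.

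\emph{Lowering the order of vanishing.} Suppose that $R$ is defined by non-vanishing conditions which do not involve the points $x_i$. Suppose also that on $R$ the section $f$ of $\cV\otimes\cL$ is non-zero at the nodes and vanishes to order at most $d$ at $p_j$, where $d\geq1$. We construct $R^+$ with the same properties and with order at most $d-1$, such that $\langle R^+\rangle-\langle R\rangle$ is ambient.

Blow up $p_j\times0$ in $\mathcal C\times\mathbb A^1$, with exceptional curve $\mathcal E$. Replace $\cL$ by $\cL(-d\mathcal E)$ and $p_j$ by its strict transform. Let $\sigma$ be the coordinate on $\mathbb A^1$ and $s$ a local coordinate at $p_j$. A section on the new curve is a section $f=\sum f_is^i$ on the old one, together with vectors $u_0,\ldots,u_{d-1}$ satisfying
\[f_i=\sigma^{d-i}u_i\qquad(0\leq i<d).\]
The condition at $p_j$ is $u_0\in\ell_j$. For $\sigma=0$ the section is $f/s^d$ on the old curve, and it is $u_0+\cdots+u_{d-1}s^{d-1}+f_ds^d$ on $\mathcal E$. Let $R_1$ be the open part of the new space $Q$ on which $f\in R$. If $\sigma=0$ then $f_d\neq0$, so the section is non-zero at the new node.

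The stack $R_1$ is affine over $R$. Its structure sheaf $\mathsf A$ is graded, with $\deg\sigma=-1$ and $\deg u_i=d-i$, and inverting $\sigma$ gives $R\times\mathbb G_m$. The monomials of degree 0 in $\sigma$ and the $u_i$ are monomials in the $f_i$. Hence
\[R^+=[(R_1\setminus\{u=0\})/\mathbb G_m]\]
is a stacky Proj, and the map $\varrho:R^+\to R$ is proper. On $R^+$ the order of vanishing at $p_j$ is at most $d-1$.

Let $\mathsf B$ be the derived quotient of $\mathsf A$ by $\sigma$. Let $R^0$ be the derived space of the sections $f/s^d$ of $\cV\otimes\cL(-dp_j)$ which occur for $\sigma=0$. No incidence condition is imposed on them at $p_j$, so $R^0$ is the pull-back of a stack which is proper over $T^{(j)}$. The locus $\sigma=0$ is the derived zero locus, in the graded vector bundle over $R^0$ with coordinates $u_0,\ldots,u_{d-1}$, of the coefficients of $s,\ldots,s^{3d-1}$ in $\Phi(u_0+\cdots+f_ds^d)$. Thus $\mathsf B$ is a Koszul complex with generators of positive degree, and $x_j$ enters it only through the line $\ell_j$ containing $u_0$.

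In particular $\mathsf B_n=0$ for $n<0$, so $[\mathsf A_0]=[\cO_R]$. For large $n$, Serre's theorem gives $[\mathsf A_n]=\varrho_*[\cO_{R^+}(n)]$. Comparing consecutive degrees by multiplication with $\sigma$, we find
\[\varrho_*[\cO_{R^+}]-[\cO_R]=\sum_{n\geq0}\big(\varrho_*[\cO_{\mathrm{Proj}\,\mathsf B}(n)]-[\mathsf B_n]\big),\]
a finite sum. By the Koszul resolution and the cohomology of weighted projective bundles, each term is $[\cO_{R^0}]$ times a Laurent polynomial in $\ell_j$ whose coefficients do not involve $x_j$. The projection formula and flat base change show that it pushes forward to an ambient class.

\emph{Conclusion.} Apply this construction for $d=k,\ldots,1$ at each $p_j$ in turn. On the final stack $f(p_j)$ spans $\ell_j$. Each component of the $j$th chain maps to a smooth cubic, hence to a point, and $f$ is non-zero at the nodes. Therefore $x_j$ lies on the section $\Sigma$ defined by the main component. The final class is thus supported on finitely many of the $\Sigma^r$, which have codimension $r$.

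Take the $r$th Newton class. It shows that $r!\,\xi|_{T_0}$ is an integral combination of the $\Sigma^r$ and of classes $H_j^a\,\mathrm{pr}_j^*\zeta$, with $\zeta$ restricted from $\PP^1\times S^{r-1}$. Corollary \ref{diag} applies to the latter classes and to those supported outside $T_0$. So modulo negligible classes we have $c\xi=b\Sigma^r$, where $b\in\ZZ$, $c$ depends only on $r$, and $\Sigma$ is now the section of degree $e$.

We claim that $c$ divides $b$. Embed the residue field in $\CC$ and take an isotropic vector $w\in\Lambda$. Integration against $w^{\times r}$ takes integral values and kills negligible classes, so $c$ divides $b(\lambda,w)^r$. The isotropic vectors generate $\Lambda$, and $\lambda$ is primitive in $\Lambda^*$. The claim follows, and we put $a_{k,e}=b/c$.

If $e=k$, then $\Sigma$ is the only section of degree at most $k$, and $f$ has no zeros. The $(-2)$-curve $\Sigma$ deforms exactly as far as its class does, and in characteristic 0 this is a reduced divisor. The initial stack $R$ is then the reduced scheme $\Sigma^r\cap T_0$, of the expected dimension. Hence $a_{k,k}=1$.
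\end{proof}

\section{From K3 Surfaces to Abelian Surfaces\label{Mod}}

In this Section we identify the solutions of the recursion with cusp forms, and then restrict to Kummer surfaces.

\subsection{Modularity on the Moduli Space of K3 Surfaces}

Let $B_e$ parametrize the classes $\beta$ with $\beta^2=-2$, $\beta F=1$, and $\beta H=e$. It is finite and unramified over $B$, and is locally defined by one equation. By Lemma \ref{NL} it has no vertical components. As $\chi(\beta)=1$, the universal class is represented by a line bundle. Let $Z_r(e)\in\cR_r$ be the push-forward of $\beta^{\times r}$, and put
\[\Theta_r=\sum_{e\geq1}Z_r(e)q^{(3e-1)/9}.\]
Lemma \ref{NL} gives $Z_r(e)=\sum d^rz_{e'}$, summed over $d\equiv1\pmod3$ and $e'$ with $d^2(3e'-1)=3e-1$. So the $Z_r(e)$ and the $z_e$ generate the same group.

Define
\[\psi(\tau)=\eta(\tau/3)^7\eta(\tau)^3,\qquad\mathfrak S_l=\psi\cdot M_{l-5}(\Gamma^1(3)).\]
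The ring of modular forms for $\Gamma^1(3)$ is freely generated in weights 1 and 3. Therefore
\begin{equation}\label{dim}
\dim\mathfrak S_{10+r}=\lfloor(r+5)/3\rfloor+1=k_0.
\end{equation}

For a negative definite even lattice $K$ and a homogeneous harmonic polynomial $\mathfrak p$ we write $\theta_{\mathfrak p}=\sum_{\delta\in K^*}\mathfrak p(\delta)q^{-\delta^2/2}e_\delta$. If the discriminant form of $K$ is identified with that of $\Lambda$, we denote by $\theta^1_{\mathfrak p}$ the sum of the components 1, 4, and 7.

\begin{lem}\label{basis}
If $\deg\mathfrak p>0$ then $\theta^1_{\mathfrak p}$ lies in $\mathfrak S_l$, where $l$ is its weight. The series $\theta^1_{\mathfrak p}$ with $K$ of rank 16 and $\deg\mathfrak p=r+2$ span $\mathfrak S_{10+r}$.
\end{lem}

\begin{proof}
Let $S$ and $T$ be the usual generators of $SL_2(\ZZ)$. The group $\Gamma^1(3)$ is generated by $T^3$ and $STS^{-1}$. The functional $f\mapsto f_1+f_4+f_7$ is an eigenvector of $T^3$ with eigenvalue $e^{4\pi i/3}$. It is fixed by $STS^{-1}$, because its Fourier transform is supported on the isotropic subgroup $3\ZZ/9\ZZ$. It thus transforms by a character $\chi$ of $\Gamma^1(3)$. Its eight translates under the coset representatives $\pm1$, $\pm T$, $\pm T^2$, and $\pm S$ are linearly independent. Hence the representation induced from $\chi$ is a direct summand of the Weil representation, and the functional maps the vector valued cusp forms of weight $l$ onto $S_l(\Gamma^1(3),\chi)$. The form $\psi$ has character $\chi$, has no zeros in the upper half-plane, and has the least possible positive order at both cusps. So this space is $\mathfrak S_l$.

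It remains to quote M\"uller's solution of the basis problem \cite{Mu}. Suppose that a genus of definite even lattices has even rank $n>6$, and that all the $p$-ranks of its discriminant group are less than $n-2$. Then its theta series with harmonic polynomials, under all identifications of the discriminant forms, span a space containing all the vector valued cusp forms of weight at least $n/2$. Here $n=16$ and the discriminant group is cyclic.
\end{proof}

The Gram matrix of $1$, $F$, $H$, and $FH$ under integration along the fibers is invertible over $CH(B)_\QQ$. Subtracting the corresponding projector from $\Delta$ gives a self-transpose relative projector $\pi_\Lambda$ on $\cS$. It kills these four classes, and on the cohomology of a fiber it is the projection onto $\Lambda_\QQ$.

\begin{lem}\label{tori}
For every $f\in\mathfrak S_{10+r}$ and every $e_0$, there is a homomorphism $\cR_r\to\CC$ taking the first $e_0$ coefficients of $\Theta_r$ to those of $f$.
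\end{lem}

\begin{proof}
Let a closed oriented real surface map to $B(\CC)$, and let $w$ be a flat isotropic section of the local system $\Lambda_\CC$ over it. By the Leray spectral sequence, $w$ lifts to a cohomology class $\tilde w$ on the total space of the K3 family, and we may assume that $\pi_\Lambda\tilde w=\tilde w$. Integration against $\tilde w^{\times r}$ is a functional on $CH^{r+1}(\cS^r)$. It kills the classes $(a)$--$(c)$ of Definition \ref{negl} by construction. It kills $(d)$ because the surface can be moved off any subset of complex codimension 2. Its value on $Z_r(e)$ is the intersection number of the surface with $B_e$, each point being weighted by $(\lambda,w)^r$.

Let $K$ be a lattice of rank 16 as in Lemma \ref{basis}. Then $\Lambda\cong U\oplus U\oplus K$ by \cite{Ni}. Let $e_i,f_i$ be the standard bases of the two hyperbolic planes, and consider the Eichler transformations
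\[E(e,v):x\mapsto x+(x,e)v-(x,v)e-\tfrac12v^2(x,e)e.\]
Take orthogonal vectors $v$ and $v'$ in $K$, and an isotropic $w\in K_\CC$ orthogonal to both. Choose $v_0\in K_\RR$ with $(\delta,v_0)\notin\ZZ$ for all non-zero $\delta\in K^*$. For $(a,b)\in\RR^2$ and large $y$ define the period
\[\Omega(a,b)=E(e_1,av)E(e_2,bv')E(e_1,v_0)E(e_2,v_0)\big(f_1+ye_1+i(f_2+ye_2)\big).\]
This map is equivariant for the commuting elements $E(e_1,v)$ and $E(e_2,v')$ of the discriminant kernel, and these elements fix $w$.

A vector $\lambda\in\Lambda^*$ orthogonal to $\Omega(a,b)$ satisfies $-\lambda^2\geq2y\big((\lambda,e_1)^2+(\lambda,e_2)^2\big)$. If $y$ is large in terms of $\lambda^2$, this forces $\lambda=\delta+n_1e_1+n_2e_2$ with $\delta\in K^*$. For such a vector,
\[(\lambda,\Omega(a,b))=\big(n_1+(\delta,av+v_0)\big)+i\big(n_2+(\delta,bv'+v_0)\big).\]
So the torus $\RR^2/\ZZ^2$ meets the hyperplanes with a given $\delta\neq0$ transversally, with signed count $(\delta,v)(\delta,v')$. In particular it meets the hyperplanes of roots in finitely many points. Choosing a local inverse of the period map at each of them, we lift the torus to the moduli space. Having real dimension 2, it lifts further to $\mathfrak B(\CC)$ and to $B(\CC)$.

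For large $y$, the resulting functional takes the first $e_0$ coefficients of $\Theta_r$ to those of $\theta^1_{\mathfrak p}$, where $\mathfrak p(\delta)=(\delta,v)(\delta,v')(\delta,w)^r$. These polynomials are harmonic. Rational orthogonal pairs are dense among real ones, so their span is stable under $O(K_\RR)$. It is therefore the whole space of harmonic polynomials of degree $r+2$, and Lemma \ref{basis} finishes the argument.
\end{proof}

\begin{thm}\label{K3}
For $r\geq3$ the series $\Theta_r$ is bounded and lies in $\mathfrak S_{10+r}$.
\end{thm}

\begin{proof}
The recursion of Proposition \ref{local} is monic. So every $cz_e$ lies in the group generated by $cz_1,\ldots,cz_{k_0-1}$ and the $c\varepsilon_k$, and boundedness follows from Proposition \ref{Euler}. The same propositions show that the $z_e$ span a space of dimension at most $k_0$ in $\cR_r\otimes\QQ$. The images of $\Theta_r$ under homomorphisms to $\CC$ thus form a space of dimension at most $k_0$. Being finite-dimensional, it is closed in the $q$-adic topology, so it contains $\mathfrak S_{10+r}$ by Lemma \ref{tori}. By \eqref{dim} the two spaces are equal.
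\end{proof}

\subsection{Restriction to Kummer Surfaces}

The Kummer surface of the geometric generic fiber of $\cA$ has transcendental lattice $L(2)$. Denote its N\'eron--Severi lattice by $N'$. By \cite[Theorems 1.12.4 and 1.14.4]{Ni}, $L(2)$ embeds primitively in $II_{2,10}$, and its primitive embedding in the K3 lattice is unique up to isometry. Hence
\[N'\cong II_{1,9}\oplus K,\]
where $K=L(2)^\perp\subseteq II_{2,10}$ is negative definite of rank 9.

Write $II_{1,9}=(\ZZ F\oplus\ZZ\beta_0)\oplus E_8(-1)$, with $F^2=0$, $\beta_0F=1$, and $\beta_0^2=-2$. We embed $M$ by $H=3\beta_0+7F+v$, where $v\in E_8(-1)$ has square $-4$. Then $\Lambda=K'\oplus II_{2,10}$ with $K'$ of rank 8. Since $\beta_0H=1$, the set $\Lambda_1\cap K'^*$ contains a vector of square $-\frac49$. It is unique, because the difference of two such vectors lies in an even lattice and has square at least $-\frac{16}9$. As $\dim\mathfrak S_5=1$, we can choose $u\in K'$ such that the theta series $\theta^1_u$ of $K'$ with the linear polynomial $(u,\cdot)$ is a non-zero multiple of $\psi$.

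\begin{lem}\label{Kummer}
There are a regular finite flat cover $Y$ of the complement of a finite set in $X^\circ$, a smooth projective model $S\to Y$ of the Kummer surface, and an identification of its generic Picard lattice with $N'$, such that $F$ and $H$ define a map $Y\to\mathfrak B$. At the generic points of vertical curves, $S$ has geometric Picard number 19.
\end{lem}

\begin{proof}
The hyperplanes orthogonal to the non-zero vectors of $N'^*$ of square at least $-2$ are locally finite in the positive cone. Choose $h\in N'$ inside a chamber whose closure contains $H$. After a finite extension of the function field and a change of the identification by reflections and a sign, $N'$ consists of line bundles on the generic fiber and $h$ is ample.

Consider a point of codimension one in $X^\circ$, and pass to a complete discrete valuation ring above it with algebraically closed residue field. The Kummer surface has potentially good reduction there. This is classical if the residue characteristic is not 2. In residue characteristic 2 it is \cite[Theorem 1]{LS}, which requires $\cA$ to have good, non-supersingular reduction. By the existence and termination of flops \cite[Section 4]{LM}, there is a smooth model on whose special fiber $h$ is nef. A root on that fiber projects to a vector of $N'^*$ of square at least $-2$. So $H$ is nef too, and every root orthogonal to $h$ is orthogonal to $N'$.

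There are no such roots. In characteristic 0 they would lie in $L(2)$, where all squares are divisible by 4. In characteristic $p$, the specialized Kummer correspondence embeds the divisor classes orthogonal to $N'$ into those of the Abelian surface orthogonal to $N$, and the latter vanish on $X^\circ$. This proves that $h$ is ample, and it gives the Picard number.

These models are points of the Deligne--Mumford stack of polarized K3 surfaces. Passing to an \'etale chart, we see that they are defined over finite extensions of the function field. The generic fiber spreads out over all but finitely many points of codimension one, so a single Galois extension suffices. Let $Y$ be the normalization in it, with finitely many closed points removed. Finally, the unimodular lattice $II_{1,9}$ stays non-degenerate in $H^1(\Omega^1)$ of every fiber. Hence $F$ and $H$ are independent there, and $M$ is primitive.
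\end{proof}

\begin{lem}\label{span}
Let $K$ be a negative definite even lattice of rank at least 3. At every point $\tau$ of the upper half-plane, the vectors $\theta_{\mathfrak p}(\tau)$ with $\deg\mathfrak p\geq1$ span $\CC[K^*/K]$.
\end{lem}

\begin{proof}
Suppose that $(c_\delta)$ annihilates these vectors, and put
\[\vartheta(x)=\sum_{\delta\in K^*}c_\delta q^{-\delta^2/2}e^{2\pi i(\delta,x)},\qquad x\in K_\CC.\]
For isotropic $x$ all the powers of $(\cdot,x)$ are harmonic, so $\vartheta$ is constant on the isotropic cone. The function $|\vartheta(x)|\exp\big(\pi(\Im x)^2/\Im\tau\big)$ descends to the compact torus $K_\CC/(K+\tau K)$, and it tends to 0 at infinity on each isotropic line. A complex line has dense image in this torus unless it lies in one of countably many hyperplanes. These do not cover the cone, which is irreducible and spans $K_\CC$. Hence $\vartheta=0$, and all the $c_\delta$ vanish.
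\end{proof}

\begin{prop}\label{open}
The series $\sum y_{n,\gamma}q^ne_\gamma$ is bounded in $CH^{m+1}(W_\QQ)$. Its image in $\Cl(X^\circ)$ is a cusp form of weight $\frac32+m$ and representation $\rho_L^*$.
\end{prop}

\begin{proof}
We may replace $X^\circ$ by the cover $Y$ of Lemma \ref{Kummer}. Let $\Gamma_0$ be the closure of the Kummer correspondence from $S$ to $\cA$, and put $\Gamma=\pi_L\circ\Gamma_0\circ\pi_\Lambda$. Then $\Gamma\circ\Gamma^t=2(\pi_L+\nu)$, where $\nu$ is self-transpose and homologically trivial on the generic fiber. By \cite{Ki} a power of $\nu$ lies in $\Fil^1$, so $\nu$ is nilpotent modulo $\Fil^2$ by Lemma \ref{fil}. Replacing $\Gamma$ by $(1+\nu)^{-1/2}\circ\Gamma$, we may assume that
\begin{equation}\label{isom}
\Gamma\circ\Gamma^t=2\pi_L\pmod{\Fil^2}.
\end{equation}
On cohomology $\Gamma$ kills $N'$, and it maps $L(2)$ to $L$ by multiplication by 2.

Lift the elements of $K$ and $K'$ to rational divisor classes on $S$ which are fixed by $\pi_\Lambda$. Their images under $\Gamma$ are symmetric, rigidified, and trivial in cohomology, so they vanish. Let $\mathfrak p$ be a harmonic polynomial of degree $j\geq1$ which is integral on $K^*$, and put $r=m+j+1$. Define a relative correspondence $\Xi_{\mathfrak p}$ from $S^r$ to $\cA^m$ as follows: symmetrize, apply $\Gamma$ to the first $m$ factors, integrate the next $j$ factors against $\mathfrak p$ and the last one against $u$, and apply $P_m$.

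The contraction of $\Xi_{\mathfrak p}$ with $1$, $F$, $H$, or $FH$ vanishes because of $\pi_\Lambda$. Its contraction with $\Delta$ vanishes modulo $\Fil^2$. Indeed, for two of the first $m$ factors this follows from \eqref{isom} and the definition of $P_m$. For the other pairs it follows from the vanishing just observed, the harmonicity of $\mathfrak p$, and the orthogonality of $K$ and $K'$. So pull-back followed by $\Xi_{\mathfrak p}$ defines a homomorphism from the codimension $r+1$ part of $\cR_r$ to $\Cl(Y)$. Only finitely many identities between correspondences were used, and $\Fil^2$ is zero over the curve $Y_\QQ$. Hence an integral multiple of $\Xi_{\mathfrak p}$ also defines a homomorphism to the integral Chow group of $W$ over $Y_\QQ$.

We compute the image of $\Theta_r$. The Gysin pull-back of $B_e$ is a cycle on $B_e\times_{\mathfrak B}Y$ lying over divisors of $Y$ (we suppress the auxiliary vector bundle). Its components on which $\beta\in N'_\QQ$ contribute nothing, because $\Gamma$ kills $\beta$ and $m\geq1$. By Lemma \ref{Kummer} they include all the vertical components, as well as those arising from excess intersection. The other components are horizontal, and can be read off over $\CC$. They correspond to the vectors of $\Lambda_1=(\Lambda_1\cap K'^*)\oplus II_{2,10}$ whose projection $\lambda$ to $L(2)^*=\frac12L^*$ is non-zero. The multiplicity is the order of vanishing of the pairing of $\lambda$ with the period, exactly as for $\cA$. For $\delta\in\frac12L^*/L\cong K^*/K$ put
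\[g_\delta=\sum_{\lambda\in L+\delta,\ \lambda^2<0}P_m(\lambda^m\otimes\lambda^\perp)\,q^{-\lambda^2},\]
with $\lambda$ taken modulo monodromy and its norm computed in $L$. We have shown that, up to a non-zero constant,
\begin{equation}\label{product}
\Xi_{\mathfrak p}(\Theta_r)=\psi\cdot\langle g,\theta_{\mathfrak p}\rangle,\qquad\text{where}\quad\langle g,\theta_{\mathfrak p}\rangle=\sum_\delta g_\delta\theta_{\mathfrak p,\delta}.
\end{equation}
For $\gamma\in L^*/L$, the series $g_\gamma(\tau/2)$ is a fixed non-zero multiple of $\sum_ny_{n,\gamma}q^n$. Over $Y_\QQ$, both statements hold integrally after multiplication by one integer which does not depend on the coefficient. This is because the correspondences have fixed denominators, and two symmetric divisor classes on an Abelian surface with the same cohomology class differ by 2-torsion.

By Theorem \ref{K3} and \eqref{product}, the series $\langle g,\theta_{\mathfrak p}\rangle$ is bounded and lies in $M_{6+m+j}(\Gamma^1(3))$. It involves only integral powers of $q$, since $II_{2,10}$ is even. So it is a modular form for $SL_2(\ZZ)$.

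Consider the determinants of the square matrices with columns $\theta_{\mathfrak p}$. They are modular forms for $Mp_2(\ZZ)$ with a character. Their 24th powers, divided by suitable powers of $\eta^{24}$, are thus integral polynomials in the $j$-invariant. By Lemma \ref{span} these polynomials have no common root, so finitely many of them generate an ideal containing an integer $c\neq0$. Cramer's rule now expresses $cg_\delta$ as a finite linear combination of the series $\langle g,\theta_{\mathfrak p}\rangle$, whose coefficients are holomorphic on the upper half-plane and have integral Laurent expansions. Hence $g$ is bounded, and its images under homomorphisms to $\CC$ are holomorphic. The series $\theta_{\mathfrak p}$ has weight $\frac92+j$ and representation $\rho_{L(2)}$. By Lemma \ref{span} again, $g$ transforms with weight $\frac32+m$ and representation $\rho_{L(2)}^*$.

It remains to pass from $L(2)$ to $L$. Replacing $\lambda$ by $2\lambda$ gives
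\[\sum_{2\delta=\gamma}g_\delta(2\tau)=2^{-m}g_\gamma(\tau/2)\qquad(\gamma\in L^*/L).\]
Substitute this into the inversion formula for $g$ at the point $2\tau$. The discriminant group of $L(2)$ is 8 times as large as that of $L$, and $2^{3/2+m}\cdot2^{-m}/\sqrt8=1$. We thus obtain the inversion formula of $\rho_L^*$ for the vector $\big(g_\gamma(\tau/2)\big)_\gamma$. Its behavior under $\tau\mapsto\tau+1$ is clear, and it has no constant term.
\end{proof}

\section{Relations between Heegner Cycles over $\ZZ$\label{Rel}}

It remains to put back the exceptional curves. We first improve the model. Choose a polarization of $\cA$, and a finite surjection from a scheme to the corresponding moduli stack. Pull back to this scheme, normalize, compactify relative to it, and resolve the singularities of the resulting surface. By the properties of $\Cl$, modularity on the new model implies modularity on $X$.

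We may therefore assume that $X$ is proper over the moduli stack. By Lemma \ref{exc}, the Abelian surface over an exceptional curve has potentially good reduction everywhere, so the exceptional curves are proper. After further blowing up, the finitely many fibers containing them have smooth components with normal crossings.

\subsection{Intersections with Vertical Cycles}

For an exceptional curve $C$ put $V(C)=P_mCH^m(W_C)_\QQ$. The sequence
\begin{equation}\label{loc}
\bigoplus_CV(C)\longrightarrow\Cl(X)\longrightarrow\Cl(X^\circ)\longrightarrow0
\end{equation}
is exact. As $C$ is proper, intersection numbers define a pairing $\Cl(X)\times V(C)\to\QQ$.

Let $K_C$ be the complement of $N$ in the geometric generic N\'eron--Severi group over $C$. It is negative definite, of rank 3 in the supersingular case and of rank 1 in the ordinary case. Over a finite cover $C'$ of $C$, the surface is isogenous to a constant $E^2$. The twisted motive cut out by $P_m$ is the sum of a trivial motive, spanned by $P_m(K_{C,\QQ}^{\otimes m})$, and a complement. The complement is zero in the supersingular case. In the ordinary case its Frobenius eigenvalues are $(\alpha/\overline\alpha)^j$ with $0<|j|\leq m$, where $\alpha$ is an eigenvalue of $E$. Tensoring with $h^1(C')$ or $h^2(C')$ changes the weight. Hence \eqref{Soule} gives
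\begin{equation}\label{VC}
V(C)\subseteq P_m(K_{C,\QQ}^{\otimes m}).
\end{equation}

\begin{prop}\label{vertical}
For every $\nu\in V(C)$, the series $\sum\langle y_{n,\gamma},\nu\rangle q^ne_\gamma$ is a cusp form of weight $\frac32+m$ and representation $\rho_L^*$.
\end{prop}

\begin{proof}
We may pass to a cover $C'$ as in Lemma \ref{exc}. Up to a fixed factor, $\langle y_{n,\gamma},\nu\rangle$ is a sum over the connected components of $Z_{n,\gamma}\times_XC'$, each weighted by $(\lambda^m,\nu)$. A finite component counts with its length, and a copy of $C'$ counts with the degree of $\det\mathrm{Lie}\,\cA^\vee$. If $\cA$ is constant over $C'$, only the second kind occurs and the series is 0.

Otherwise it suffices to compute on the Moret-Bailly family. By Lemma \ref{MBNS}, the element $h\in N_0$ counts with multiplicity
\[\phi(\overline h)=\begin{cases}1-p&\overline h=0,\\1&\mathrm{rank}\,\overline h=1,\\0&\mathrm{rank}\,\overline h=2.\end{cases}\]
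The space $N_1^*/N_1$, with the form $\det\overline h$, is the non-split quadratic space of dimension 4 over $\FF_p$. It has $p^2+1$ isotropic lines, and $\phi$ is the sum of their characteristic functions minus $p^2+p$ times that of the origin. The Fourier sum of $\phi$ at $x$ is therefore $p\,n_x-p^2-p$, where $n_x$ is the number of isotropic lines orthogonal to $x$. This number is $p^2+1$ for $x=0$, it is 1 for non-zero isotropic $x$, and it is $p+1$ otherwise. So the Fourier sum equals $-p^2\phi$, also when $p=2$. The lattice $N_1$ has signature $(1,5)$, hence Weil index $-1$, and $\phi$ is supported on isotropic vectors. Thus $\phi$ is invariant under $\rho_{N_1}$.

Extended by zero to the dual of the sublattice $N\oplus K_C\subseteq N_1$, it gives an invariant vector of $\rho_N\otimes\rho_{K_C}$. By \eqref{VC}, $\nu$ is a harmonic polynomial of degree $m$ on the ternary lattice $K_C$. Our series is the contraction of this invariant vector with the cusp form $\theta_\nu$, so it has weight $\frac32+m$ and representation $\rho_N=\rho_L^*$.
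\end{proof}

The next statement is Zariski's lemma with coefficients.

\begin{lem}\label{Zariski}
The intersection form on $\bigoplus_CV(C)$ is definite.
\end{lem}

\begin{proof}
Let $\sum a_iC_i$ be a connected component of a fiber of $X$ which contains exceptional curves. Consider $\nu=\sum a_i\nu_i$ with $\nu_i\in V(C_i)$, where $\nu_i=0$ if $C_i$ is not exceptional. Every proper $C_i$ has intersection number 0 with the fiber. Hence
\[\langle\nu,\nu\rangle=-\sum_{i<j}\ \sum_{x\in C_i\cap C_j}a_ia_j\deg(x)\big(\nu_i(x)-\nu_j(x)\big)^2.\]
By \eqref{VC}, the values at $x$ lie in $P_m(K_{x,\QQ}^{\otimes m})$, where $K_x$ is the complement of $N$ in the geometric N\'eron--Severi group at $x$. The form on this space is definite of sign $(-1)^m$. This is clear if $K_x$ has rank 3. In rank 1 it holds because $(P_m\lambda^m)^2$ is a positive multiple of $(\lambda^2)^m$.

So the form is semi-definite, and $\langle\nu,\nu\rangle=0$ forces the $\nu_i$ to agree at all the intersection points. If some $C_i$ is not exceptional, connectedness gives $\nu=0$. Otherwise $\bigcup C_i$ is proper, and the $\nu_i$ glue to a section over it of the $\ell$-adic local system cut out by $P_m$. Over the Witt vectors of $\overline\FF_p$, this curve is the special fiber of a proper open and closed subscheme of $X$. By proper base change the section extends to its generic fiber. There the geometric monodromy is Zariski dense in $SO(L)$, which has no invariant harmonic tensors of degree $m\geq1$. Thus $\nu=0$ again.
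\end{proof}

We now have all the ingredients of the main result.

\begin{thm}\label{main}
Let $X$ and $\cA$ be as in Section \ref{Cyc}, and let $m\geq1$.
\begin{enumerate}[$(i)$]
\item The series $\sum y_{n,\gamma}q^ne_\gamma$, with coefficients in $CH^{m+1}(W)_\QQ$, lies in $S_{3/2+m}(\rho_L^*)$.
\item There is an integer $c>0$ such that the $cy_{n,\gamma}$ generate a free Abelian subgroup of $CH^{m+1}(W_\QQ)$ of rank at most $\dim S_{3/2+m}(\rho_L^*)$. If a finite family of integers $a_{n,\gamma}$ annihilates the coefficients of every form in this space, then $\sum a_{n,\gamma}cy_{n,\gamma}=0$ in $CH^{m+1}(W_\QQ)$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $(a_{n,\gamma})$ be a finite family of complex numbers which annihilates these cusp forms, and put $\xi=\sum a_{n,\gamma}y_{n,\gamma}\in\Cl(X)\otimes\CC$. By Proposition \ref{open} and \eqref{loc}, $\xi$ is the image of some $\nu\in\bigoplus V(C)\otimes\CC$. By Proposition \ref{vertical}, $\nu$ is orthogonal to every $V(C)$. Lemma \ref{Zariski} gives $\nu=0$, so $\xi=0$. Since the space of cusp forms is finite-dimensional, it is cut out by such relations, and $(i)$ follows.

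By Proposition \ref{open}, some multiple of the $y_{n,\gamma}$ generates a finitely generated subgroup of $CH^{m+1}(W_\QQ)$. Multiplying further by the order of its torsion subgroup, we obtain a free group. It injects into the rational Chow group, where $(i)$ gives the relations and the bound on the rank.
\end{proof}

By \cite[Theorem 3.1]{B}, the families $a_{n,\gamma}$ include the principal parts of the weakly holomorphic modular forms of weight $\frac12-m$ and representation $\rho_L$. So the relations which \cite{Ze} obtains from singular theta lifts become, after harmonic projection, rational equivalences on every regular model.

\subsection{Arithmetic Chow Groups, Cusps, and Further Questions\label{Compl}}

\begin{cor}\label{arith}
Assume that $X$ is projective over $\ZZ$. Then $y_{n,\gamma}$ has a unique lift $\widehat y_{n,\gamma}\in\widehat{CH}^{m+1}(W)_\QQ$ which has curvature zero and is fixed by $P_m$. The series $\sum\widehat y_{n,\gamma}q^ne_\gamma$ lies in $S_{3/2+m}(\rho_L^*)$.
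\end{cor}

\begin{proof}
The classes of curvature zero form a module $\widehat{CH}(W)_0$ over the ordinary Chow ring, so relative correspondences act on them. By \cite[Theorem 3.3.5]{GS}, the group $\widehat{CH}^{m+1}(W)_0$ surjects onto the homologically trivial classes in $CH^{m+1}(W)$, and the kernel comes from $H^{2m}(W(\CC),\RR)$. The local system cut out by $P_m$ has neither invariants nor coinvariants on $X(\CC)$, so $P_m$ kills $H^{2m}$ and $H^{2m+2}$. Therefore $P_m\widehat{CH}^{m+1}(W)_{0,\QQ}\to\Cl(X)$ is an isomorphism.
\end{proof}

In the split case, let $X$ be the Katz--Mazur model of the open modular curve of full level $D$, where $D$ is a product of two coprime integers which are at least 3. Let $\mathcal E$ be the universal elliptic curve, and take any $\cA$ with an isogeny $\mathcal E^2\to\cA$. Let $\overline W$ be Deligne's regular compactification of $\mathcal E^{2m}$ over $\ZZ$ (see \cite[Section 2.2]{Zh}). Torsion translations, inversions, and permutations of the factors generate a finite group acting on $\overline W$. Let $\epsilon$ be Scholl's character of this group \cite{Sc}, which is trivial on translations and equals $-1$ on single inversions and on transpositions. Pull $y_{n,\gamma}$ back to $\mathcal E^{2m}$, extend it to $\overline W$, and apply $\sum_g\epsilon(g)g$.

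\begin{cor}
The conclusions of Theorem \ref{main} and Corollary \ref{arith} hold for these cycles on $\overline W$, with the $\epsilon$-part in place of the image of $P_m$.
\end{cor}

\begin{proof}
The boundary of $\overline W$ is stratified by finitely many split tori over $\ZZ[\zeta_D]$. The closures of the strata generate its rational Chow group, as well as the integral Chow group of its generic fiber. We claim that each stratum is stable under an element with $\epsilon=-1$.

If some coordinate of the stratum lies in the smooth part of the N\'eron polygon, take an inversion in that coordinate followed by a translation. If all the coordinates are nodes, the stratum corresponds to a simplex in Deligne's triangulation of the cube $[0,1]^{2m}$. The stabilizer of the point acts through the symmetry group of the cube, on which $\epsilon$ is the determinant. The triangulation is the barycentric one, except that the edges of the cube are not subdivided. So each simplex is either a proper face of a barycentric chamber, or the union of two barycentric simplices interchanged by a reflection. In both cases a reflection preserves it.

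Restriction to $\mathcal E^{2m}$ is therefore injective on the rational $\epsilon$-part, and on the generic fiber its kernel on integral Chow groups is finitely generated. This gives both parts of Theorem \ref{main}. The proof of Corollary \ref{arith} applies as well, since the $\epsilon$-part of the cohomology lies in degree $2m+1$ \cite[Theorem 1.2.1]{Sc}.
\end{proof}

The harmonic projection cannot be omitted from Theorem \ref{main}. Suppose that $X_\QQ$ is projective and $m$ is even. Contracting the $m$ factors in pairs and taking degrees turns the unprojected cycles into a fixed non-zero multiple of $n^{m/2}\deg Z_{n,\gamma}$. These numbers are non-negative and not all zero. They are not the coefficients of a cusp form, since a cusp form tends to 0 as $\tau\to0$ along the imaginary axis.

Our cycles are in general different from admissible extensions, which are orthogonal to all vertical cycles. By Proposition \ref{vertical}, their intersections with a non-constant supersingular component are ternary theta series. By Lemma \ref{span} these do not vanish for all $m$, once $K_C$ is defined over the component.

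Three questions remain. We do not determine the constant $c$ in Theorem \ref{main}. We do not bound the torsion on the arithmetic scheme itself, because \eqref{Soule} is used at infinitely many closed points. Finally, Theorem 4.6 of \cite{Ze} is stated for lattices of any signature $(2,b_-)$, whereas we treat the case $b_-=1$ of Kuga--Sato varieties. Our relations come from K3 surfaces, so the method cannot reach large $b_-$.

\end{document}
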